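\documentclass[preprint,10pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=0.8in]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Mat}{\mathbb{R}^{m\times N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\begin{frontmatter}
\title{Validity and failure of the Euler--Lagrange equation\\ for convex functionals of fast growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a minimizer of a convex variational integral with an everywhere finite integrand need not satisfy the Euler--Lagrange equation. In every dimension $N\geq3$ we construct a smooth, uniformly convex, autonomous integrand, as coercive as one wishes, and a continuous vector-valued minimizer whose stress is integrable but not divergence free. For scalar problems in these dimensions, the bound $F\geq c|\xi|^p$ guarantees the equation if and only if $p>N-1$.

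In the positive direction, we use the mollification method of Ahmida, Chlebicka, Gwiazda and Youssfi~\cite{ACGY} to derive the Euler--Lagrange system for all local minimizers when $p>N-1$, the dependence on $x$ is balanced, and $F(x,\xi+\eta)\leq\exp(\Lambda F(x,\xi)^\gamma)$ for $|\eta|\le1$ with $\gamma<\frac1{N-1}-\frac1p$. This admits every finite tower of exponentials and needs no radial structure. For $N\geq3$ the conclusion is false whenever $\gamma>\frac1{N-1}-\frac1p$.
\end{abstract}
\end{frontmatter}

\section{Introduction and statement of the results}

A basic question on variational integrals of non-standard growth is whether their minimizers satisfy the first necessary condition for a minimum. Let $F(x,\xi)$ be finite and convex in $\xi$, and let $u:\Omega\subset\R^N\to\R^m$ minimize
\begin{equation}\label{functional}
\int_\Omega \big(F(x,Du)-f\cdot u\big)\,dx
\end{equation}
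under its own boundary values. One expects that there is a field $\sigma$ such that
\begin{equation}\label{EL}
\sigma\in L^1_{loc}(\Omega;\Mat),\qquad \sigma\in\partial F(x,Du)\ \text{ a.e.},\qquad -\dv\sigma=f\ \text{ in }\mathcal D'(\Omega).
\end{equation}
If $F$ grows faster than exponentially, the usual derivation breaks down, because $u+t\vp$ may have infinite energy for a smooth $\vp$ and every $t\neq0$. The validity of \eqref{EL} without growth restrictions was discussed as a conjecture by Cellina and his collaborators, see~\cite{CM,BCM}. To the best of our knowledge it has remained undecided even for smooth integrands $F=F(\xi)$ and $f=0$.

We show that it is false, for systems as well as for a single equation. We also prove that it is true far beyond exponential growth, and we identify the critical rate.

\subsection*{The Euler--Lagrange equation under fast growth}

If $F(x,\xi+\eta)\leq CF(x,\xi)$ for $|\eta|\leq1$, all smooth variations are admissible. This covers the $\Delta_2$-condition and exponential growth. For faster growth, the results known to us are of three kinds.

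The first kind goes through regularity theory. Lieberman~\cite{Li} treats $\exp(|\xi|^2)$, and Marcellini~\cite{Ma} treats systems with integrands $g(|\xi|)$, including iterated exponentials. The radial structure is essential there.

The second kind concerns scalar problems. Cellina and Mazzola~\cite{CM} obtain selections of the subdifferential from the Hahn--Banach theorem. Bonfanti, Cellina and Mazzola~\cite{BCM} reach certain superexponential integrands by a careful choice of cut-off functions. Caielli and Cellina~\cite{CC} prove \eqref{EL} under a condition which makes minimizers locally bounded.

The third kind restricts the boundary datum $g$ instead of the integrand. Degiovanni and Marzocchi~\cite{DM} assume that $g$ has finite energy and is locally Lipschitz. Carozza, Kristensen and Passarelli di Napoli~\cite{CKP} cover systems provided that $F(sDg)\in L^1$ for some $s>1$. See also Koch and Kristensen~\cite{KK} for extensions. Such assumptions are not available for a local minimizer, which is its own boundary datum and is only known to have finite energy.

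Minimizers violating the Euler--Lagrange equation are known from the work of Ball and Mizel~\cite{BM}. Their integrands depend on $u$, and their functionals are not convex.

\subsection*{Approximation in the Musielak-Orlicz spaces}

Gossez~\cite{Go} proved that smooth functions are modularly dense in Orlicz-Sobolev spaces without the $\Delta_2$-condition. Ahmida, Chlebicka, Gwiazda and Youssfi~\cite{ACGY} extended this to modular functions $M(x,s)$. Their idea is that a mollification at scale $\delta$ is bounded a priori by a power of $\delta$. The values of $M$ at nearby points therefore need to be compared only in a limited range of $s$. Jensen's inequality, applied to a common convex minorant, then bounds $M(x,|Du_\delta|)$ pointwise by an average of $M(\cdot,|Du|)$. Anisotropic versions are due to Borowski and Chlebicka~\cite{BC} and to H\"ast\"o~\cite{Ha}.

Modular density does not produce competitors for \eqref{functional}, since it only controls the energy of $u/\lambda$ for some $\lambda$. We use the pointwise bound instead. Consider $v=(1-\theta)u+\theta u_\delta$ with a cut-off function $\theta$. By convexity,
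\[
F(x,Dv)\leq(1-\theta)F(x,Du)+\theta\,F\big(x,Du_\delta+(u_\delta-u)\otimes D\log\theta\big).
\]
When $\delta$ is small, so is $u_\delta-u$, and $\theta$ may decay at a high exponential rate. On the other hand, $F(x,Du_\delta)$ is only polynomially large in $1/\delta$. We let $\delta$ tend to zero together with $\theta$, so that $\theta$ reaches zero within a finite distance.

Both $\delta$ and $\theta$ vary only across well-chosen spheres. This device goes back to Fonseca and Mal\'y~\cite{FM}, see also~\cite{BS,KRS}, and it is the reason why $N-1$ appears in place of $N$.

\subsection*{The framework}

Throughout, $\Omega\subset\R^N$ is open, $N\geq2$, $m\geq1$, and $f\in L^\infty_{loc}(\Omega;\R^m)$.

\begin{definition}[Integrand]
An integrand is a function $F:\Omega\times\Mat\to[1,\infty)$ which is measurable in $x$, convex in $\xi$, and bounded on compact subsets of $\Omega\times\Mat$.
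\end{definition}

The normalization $F\geq1$ can be achieved for any nonnegative $F$ by adding a constant.

\begin{definition}[Local minimizer]
A map $u\in W^{1,1}_{loc}(\Omega;\R^m)$ is a local minimizer of \eqref{functional} if $F(\cdot,Du)\in L^1_{loc}(\Omega)$ and
\[
\int_{\Omega}\big(F(x,Du+D\vp)-F(x,Du)-f\cdot\vp\big)\,dx\geq0
\]
for every compactly supported $\vp\in W^{1,1}(\Omega;\R^m)$.
\end{definition}

\subsubsection*{Assumptions}

We consider the following conditions, with constants $c,\gamma,\Lambda>0$.
\begin{enumerate}[label=($\mathcal F$\arabic*)]
\item\label{F1} There is $p>N-1$ such that $F(x,\xi)\geq c|\xi|^p$ for all $x,\xi$.
\item\label{F2} $F(x,\xi+\eta)\leq\exp\big(\Lambda F(x,\xi)^\gamma\big)$ for all $x,\xi$ and $|\eta|\leq1$.
\item\label{F3} $F(x,\xi)\leq\Lambda F(y,\xi)$ whenever $x\neq y$ and $F(y,\xi)\leq|x-y|^{-N-1}$.
\end{enumerate}
Condition \ref{F3} is a balance condition of the type introduced in~\cite{ACGY}. It holds trivially if $F$ does not depend on $x$.

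\subsubsection*{Examples}

The computations are given in the Appendix.
\begin{enumerate}
\item If $F(x,\xi+\eta)\leq CF(x,\xi)^C$ for $|\eta|\leq1$, then \ref{F2} holds with every $\gamma>0$.
\item Conditions \ref{F2} and \ref{F3} are preserved under finite sums.
\item Let $E_0(t)=t$ and $E_{k}=\exp E_{k-1}$. Let $[\,\cdot\,]_x$ be seminorms on $\Mat$ such that $[\xi]_x\leq C|\xi|$ and $[\xi]_x\leq(1+C|x-y|^\alpha)[\xi]_y$ for some $\alpha>0$. For $p>N-1$ and $k\geq1$, the integrand
\[
F(x,\xi)=(1+|\xi|^2)^{p/2}+E_k\big([\xi]_x\big)
\]
satisfies \ref{F1}--\ref{F3} with every $\gamma>0$.
\end{enumerate}

\subsection*{The results}

Our positive result requires neither differentiability of $F$ nor any information on boundary values.

\begin{theorem}\label{th:valid}
Let an integrand $F$ satisfy \ref{F1}--\ref{F3} with
\begin{equation}\label{range}
\gamma<\frac1{N-1}-\frac1p .
\end{equation}
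Then every local minimizer $u$ of \eqref{functional} satisfies \eqref{EL}, with a field $\sigma$ such that $\sigma\cdot Du\in L^1_{loc}(\Omega)$.
\end{theorem}

The next theorem shows that \eqref{EL} fails in general. It also shows that no coercivity assumption can replace \ref{F2}, and that the bound in \eqref{range} cannot be increased.

\begin{theorem}\label{th:fail}
Let $N\geq3$, $m\geq2$ and $\Omega=(0,1)^N$. There exist an integrand $F\in C^\infty(\Mat)$ with $D^2F\geq\mathrm{Id}$ and a map $u\in C(\overline\Omega;\R^m)\cap W^{1,1}(\Omega;\R^m)$ with $F(Du)\in L^1(\Omega)$ such that
\begin{itemize}
\item[a)] $u$ is the only map $v\in u+W^{1,1}_0(\Omega;\R^m)$ with $F(Dv)\in L^1(\Omega)$, and hence it minimizes $\int_\Omega F(Dv)\,dx$ in this class;
\item[b)] $DF(Du)$ and $DF(Du)\cdot Du$ are integrable over $\Omega$, but $\dv DF(Du)\neq0$ in $\mathcal D'(\Omega)$.
\end{itemize}
Moreover, either one of the following properties can be prescribed.
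\begin{itemize}
\item[1)] $F(\xi)\geq A(|\xi|)$, where $A:[0,\infty)\to[0,\infty)$ is any given nondecreasing function.
\item[2)] $F$ satisfies \ref{F1} and \ref{F2} with any given $p>N-1$ and $\gamma>\frac1{N-1}-\frac1p$.
\end{itemize}
\end{theorem}

\begin{remark}
By a), the same map $u$ minimizes \eqref{functional} for every bounded $f$. The theorem also shows that one cannot take $s=1$ in the hypothesis $F(sDg)\in L^1$ of~\cite{CKP}.
\end{remark}

\subsubsection*{The scalar case}

For $m=1$ the answer depends on coercivity alone.

\begin{theorem}\label{th:scalar}
Let $m=1$.
\begin{itemize}
\item[1)] If $N=2$, or if $F$ satisfies \ref{F1}, then every local minimizer of \eqref{functional} satisfies \eqref{EL}.
\item[2)] Let $N\geq3$, $f=0$ and
\[
F(\xi)=(1+|\xi|^2)^{\frac{N-1}2}+\exp(\exp\xi_1).
\]
There exist a bounded cylinder $\Omega$ and a datum $g$ of finite energy such that the minimizer of \eqref{functional} in $g+W^{1,1}_0(\Omega)$ does not satisfy \eqref{EL}.
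\end{itemize}
\end{theorem}

Part 1) is a truncation argument in the spirit of~\cite{CC,DM}. We include it to complete the picture and do not claim the idea as new. Part 2) disproves the scalar conjecture. Its singularity lies on a line, as in Giaquinta's example of an unbounded minimizer~\cite{Gi}. The integrand in 2) satisfies \ref{F2} with every $\gamma>0$ by Example~1, so the requirement $p>N-1$ in Theorem~\ref{th:valid} is also sharp for $N\geq3$.

\begin{remark}
Two questions on systems are not decided here. One is the borderline $\gamma=\frac1{N-1}-\frac1p$. The other is whether a growth condition is needed at all when $N=2$.
\end{remark}

\subsection*{Organization of the paper}

Section~\ref{sec:back} fixes notation. The auxiliary lemmata are stated in Section~\ref{sec:aux}, and the theorems are deduced from them in Section~\ref{sec:proofs}. The Appendix contains the proofs of the examples and of the lemmata.

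\section{Background}\label{sec:back}

For a matrix $\xi$, we write $|\xi|$ for the Euclidean norm and $\|\xi\|$ for the operator norm. The letter $C$ denotes constants which may change from line to line. By $W^{1,1}_c$ we mean the compactly supported maps in $W^{1,1}(\Omega;\R^m)$.

The difference quotients $t^{-1}(F(x,\xi+t\eta)-F(x,\xi))$ decrease, as $t\downarrow0$, to a finite limit $F'(x,\xi;\eta)$, which is sublinear in $\eta$. We have $\sigma\in\partial F(x,\xi)$ if and only if $\sigma\cdot\eta\leq F'(x,\xi;\eta)$ for all $\eta$.

Let $J\in C_0^\infty(B_1)$ be nonnegative and even, with $\int J=1$. We set $J_\delta=\delta^{-N}J(\cdot/\delta)$ and $g_\delta=J_\delta*g$. For $u\in W^{1,1}_{loc}$ the function $u_\delta(x)$ is smooth in $(x,\delta)$, and
\begin{equation}\label{ddelta}
Du_\delta=(Du)_\delta,\qquad \partial_\delta u_\delta(x)=-\int_{B_1} Du(x-\delta y)\,y\,J(y)\,dy .
\end{equation}
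The mollification of a convex function is smooth, convex, and not smaller than the function itself.

For the counterexamples we write $x=(t,y)\in\R\times\R^{N-1}$, and we split a matrix as $\xi=(\xi_t,\xi_y)$, where $\xi_t$ is the first column. When $N\geq3$ and $m\geq2$, we identify $\R^2$ with the span of the first two coordinate vectors, both in $\R^{N-1}$ and in $\R^m$. We put $z=(y_1,y_2)$, define $P:\R^{N-1}\to\R^m$ by $Py=z$, and set
\[
\mathcal R=\{y\in\R^{N-1}:\ |y|<2,\ |z|>1\}.
\]

\section{Auxiliary results}\label{sec:aux}

The first lemma is our version of the pointwise estimate of~\cite{ACGY}; compare also~\cite{BC,Ha}. It matters here that the factor inside $F$ tends to $1$.

\begin{lemma}\label{lem:jensen}
Let $F$ satisfy \ref{F3}, let $u\in W^{1,1}_{loc}(\Omega;\R^m)$, and assume that $e=F(\cdot,Du)\in L^1_{loc}(\Omega)$. For every compact $K\subset\Omega$ there are $C,\delta_0>0$ such that
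\[
F\big(x,(1-\delta)Du_\delta(x)\big)\leq C\,e_\delta(x)\qquad\text{for all }x\in K,\ 0<\delta<\delta_0 .
\]
\end{lemma}

In general $e_\delta\leq C\delta^{-N}$. On many spheres one power of $\delta$ is gained.

\begin{lemma}\label{lem:spheres}
Let $F$ satisfy \ref{F1}, let $u$ and $e$ be as above, and let $B_{3\varrho}=B(0,3\varrho)\subset\subset\Omega$. Put $\beta=1-\frac{N-1}{p}\in(0,1)$. There are a set $G\subset(\varrho,2\varrho)$ of positive measure and a constant $C$ such that, for a.e. $x$ with $|x|\in G$ and all $0<\delta\leq\varrho$,
\[
e_\delta(x)\leq C\delta^{1-N},\qquad |\partial_\delta u_\delta(x)|\leq C\delta^{\beta-1},\qquad |u_\delta(x)-u(x)|\leq C\delta^\beta,\qquad |u_\delta(x)|\leq C .
\]
\end{lemma}

\begin{definition}[Free ball]
A ball $B\subset\subset\Omega$ is free for $u$ if there is $\vp_B\in W^{1,1}_c$ such that $F(\cdot,Du+D\vp_B)\in L^1_{loc}(\Omega)$ and
\[
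u+\vp_B=(1-\theta)u+\theta w\quad\text{in }B,
\]
with a constant $\theta\in(0,1]$ and a Lipschitz map $w:B\to\R^m$.
\end{definition}

One such competitor near each point is enough for the equation. The proof combines the observation of~\cite{DM} on Lipschitz competitors with the Hahn--Banach argument of~\cite{CM}.

\begin{lemma}\label{lem:EL}
Let $u$ be a local minimizer of \eqref{functional}. If $\Omega$ is covered by balls which are free for $u$, then \eqref{EL} holds with a field $\sigma$ such that $\sigma\cdot Du\in L^1_{loc}(\Omega)$.
\end{lemma}

The last two lemmata serve for Theorem~\ref{th:fail}, and we assume in them that $N\geq3$ and $m\geq2$. The first of them says that a tube whose circular cross-sections are stretched to the limit cannot be deformed once its end is fixed.

\begin{lemma}\label{lem:tube}
Let $L,R,\delta>0$ and $Q(\xi)=|\xi_t|/L+\|\xi_y\|/R$. Let $\bar y\in\R^{N-1}$ be such that $T=(0,1)\times(\bar y+\delta\mathcal R)\subset(0,1)^N$. Then every $\vp\in W_0^{1,1}((0,1)^N;\R^m)$ satisfies
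\[
\int_T|\vp|\,dx\leq L\exp\Big(\frac{L}{R\delta}\Big)\int_T\Big(Q\big((0,RP)+D\vp\big)-1\Big)_+dx .
\]
\end{lemma}

\begin{lemma}\label{lem:insert}
Let $v:[0,1]^{N-1}\to\R^m$ be Lipschitz with constant $R/2$, and let $B(\bar y,12\delta)\subset(0,1)^{N-1}$. There is a map $\widetilde v:[0,1]^{N-1}\to\R^m$, Lipschitz with constant $R$, such that $\widetilde v=v$ outside $B(\bar y,12\delta)$ and $D\widetilde v=RP$ in $B(\bar y,3\delta)$.
\end{lemma}

\section{Proofs of main results}\label{sec:proofs}

\subsubsection*{Proof of Theorem \ref{th:valid}}

By Lemma~\ref{lem:EL} it suffices to show that a ball $B_\varrho$ is free whenever $B_{3\varrho}\subset\subset\Omega$. We place its centre at the origin. Let $e$, $\beta$ and $G$ be as in Lemma~\ref{lem:spheres}, and let $\delta_0<\min\{1,\varrho\}$ be given by Lemma~\ref{lem:jensen} for $K=\overline{B_{2\varrho}}$. Condition \eqref{range} means that $(N-1)\gamma<\beta$. Hence we can fix $a>1$ and $b>0$ such that
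\begin{equation}\label{ab}
a(N-1)\gamma<b<a\beta-1 .
\end{equation}

\emph{Step 1. The competitor.} For a number $0<s_0<\min\{|G|,\delta_0\}$, to be chosen below, define
\[
s(x)=\min\big\{s_0,\ |G\cap(|x|,\infty)|\big\}.
\]
This function is $1$-Lipschitz and equals $s_0$ on $B_\varrho$. Moreover, $|Ds(x)|\leq\chi_G(|x|)$ a.e. The set $B_*=\{s>0\}$ is an open ball contained in $B_{2\varrho}$. In $B_*$ we put
\[
\delta(x)=s(x)^a,\qquad \theta(x)=\exp\big(-s(x)^{-b}\big),\qquad w(x)=\big(1-\delta(x)\big)\,u_{\delta(x)}(x),\qquad \vp=\theta\,(w-u).
\]
The functions $\delta,\theta,w$ are locally Lipschitz in $B_*$. Thus $\vp\in W^{1,1}_{loc}(B_*)$ and
\begin{equation}\label{comb}
Du+D\vp=(1-\theta)Du+\theta\,(\zeta+\eta),
\end{equation}
where, with all mollifications evaluated at $\delta=\delta(x)$,
\[
\zeta=(1-\delta)(Du)_\delta,\qquad \eta=\big((1-\delta)\partial_\delta u_\delta-u_\delta\big)\otimes D\delta+(w-u)\otimes\frac{D\theta}{\theta}.
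\]

\emph{Step 2. The error term.} For a.e. $x$ with $|x|\notin G$ we have $\eta(x)=0$. For a.e. $x\in B_*$ with $|x|\in G$, Lemma~\ref{lem:spheres} gives $|w-u|\leq|u_\delta-u|+\delta|u_\delta|\leq C\delta^\beta$, and therefore
\[
|\eta|\leq C\delta^{\beta-1}s^{a-1}+C\delta^\beta s^{-b-1}=C\big(s^{a\beta-1}+s^{a\beta-1-b}\big).
\]
The constant does not depend on $s_0$, and both exponents are positive by \eqref{ab}. We fix $s_0$ so small that $|\eta|\leq1$ a.e.

\emph{Step 3. The energy.} By Lemma~\ref{lem:jensen} we have $F(x,\zeta)\leq Ce_\delta(x)$ in $B_*$. For a.e. $x\in B_*$ with $|x|\notin G$ this yields
\[
\theta F(x,\zeta+\eta)=\theta F(x,\zeta)\leq Cs^{-aN}\exp(-s^{-b}).
\]
For a.e. $x\in B_*$ with $|x|\in G$ it yields $F(x,\zeta)\leq C\delta^{1-N}$, so that by \ref{F2}
\[
\theta F(x,\zeta+\eta)\leq\exp\big(Cs^{-a(N-1)\gamma}-s^{-b}\big).
\]
By \eqref{ab}, both right-hand sides are bounded for $0<s\leq s_0$. Now \eqref{comb} and convexity give
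\begin{equation}\label{finite}
F(x,Du+D\vp)\leq F(x,Du)+C\qquad\text{a.e. in }B_* .
\end{equation}
In particular $D\vp\in L^1(B_*)$ by \ref{F1}. Furthermore,
\[
|\vp|\leq\theta\,(C\delta^{-N}+|u|)\leq Cs\,(1+|u|)\leq C\dist(x,\partial B_*)\,(1+|u|).
\]
Hence $\vp/\dist(\cdot,\partial B_*)\in L^1(B_*)$, and cutting off near the boundary shows that $\vp\in W_0^{1,1}(B_*)$. We extend $\vp$ by zero. In $B_\varrho$ the functions $\theta$ and $\delta$ are positive constants, so $w$ is Lipschitz there. Together with \eqref{finite} this shows that $B_\varrho$ is free.\qed

\subsubsection*{Proof of Theorem \ref{th:fail}}

We insert a dense sequence of thin stretched tubes into a smooth map. For each tube we add to the integrand a steep term which does not act on the tube itself but penalizes any further stretching.

\emph{Step 1. The initial data.} In case 1), put $p=N$ and
\[
F_0(\xi)=(1+|\xi|^2)^{p/2}+\widetilde A(\xi),
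\]
where $\widetilde A$ is a mollification of the finite convex function $\sum_{k\geq0}A(k+1)(|\xi|-k+1)_+$. Then $\widetilde A(\xi)\geq A(|\xi|)$.

In case 2), the assumption on $\gamma$ reads $1-\frac{N-1}p<(N-1)\gamma$. So we can choose $a$ close to $\frac{N-1}p$ and $q\geq p$ large such that
\begin{equation}\label{aq}
0<a<\frac{N-1}p,\qquad 1-a+\frac{ap}{q}<ap\gamma .
\end{equation}
We put
\[
F_0(\xi)=(1+|\xi|^2)^{p/2}+(1+|\xi_t|^2)^{q/2}.
\]

In both cases $p>N-1\geq2$, the function $F_0$ is smooth, $F_0\geq\max\{1,|\xi|^p\}$, and $D^2F_0\geq\mathrm{Id}$.

Let $u_0(x)=(y_1^2,0,\dots,0)$. It is Lipschitz in $\Omega$ with constant $R_0=2$. The field $\sigma_0=DF_0(Du_0)$ is smooth. The first component of $\dv\sigma_0$ is twice a diagonal entry of $D^2F_0(Du_0)$, so it is positive. We fix $\psi\in C_0^\infty(\Omega;\R^m)$ and $\kappa\in(0,1)$ such that
\begin{equation}\label{kappa}
\int_\Omega\sigma_0\cdot D\psi\,dx=1,\qquad \kappa\sup|D\psi|<1 .
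\end{equation}
We also fix a sequence $(\bar y_j)_{j\geq1}$ which is dense in $(0,1)^{N-1}$.

\emph{Step 2. The induction.} We construct numbers $\delta_j,R_j,L_j,\ve_j>0$, maps $u_j=u_j(y)$ which are Lipschitz with constant $R_j$, and smooth, convex, globally Lipschitz functions $W_j\geq0$. Suppose that this is done for all indices smaller than $j$. Put $F_{j-1}=F_0+\sum_{1\leq i<j}W_i$ and
\[
H_j(R)=\sup\big\{F_{j-1}(\xi)+(1+|\xi|)|DF_{j-1}(\xi)|:\ \xi_t=0,\ \|\xi_y\|\leq R\big\}.
\]
Note that $H_j(R)\geq R^p$. In case 2) we also have $H_j(R)\leq C_jR^p$ for $R\geq1$, where $C_j$ depends only on the previous steps.

Given $\delta_j>0$, we define
\[
R_j=L_j=2^{j+1}\ \text{ in case 1)},\qquad R_j=\delta_j^{-a},\quad L_j=R_j^{p/q}\ \text{ in case 2)},
\]
and
\[
\ve_j=\frac{\delta_j^N}{L_j}\exp\Big(-\frac{L_j}{R_j\delta_j}\Big),\qquad S_j=(0,1)\times B(\bar y_j,12\delta_j).
\]
We take $\delta_j$ so small that
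\begin{gather}
S_j\subset\Omega,\qquad R_j\geq2R_{j-1},\qquad R_j\geq L_j\geq2^{j+1},\label{c1}\\
|S_j|\,H_j(R_j)\leq2^{-jp}\min\{\kappa,\ve_1,\dots,\ve_{j-1}\},\label{c2}\\
\ve_j^{-1}\leq\exp\big(R_j^{p\gamma}\big)\qquad\text{in case 2)}.\label{c3}
\end{gather}
This is possible in case 1) because $R_j$ does not depend on $\delta_j$. In case 2) it is possible by \eqref{aq}, since
\[
|S_j|R_j^p=C\delta_j^{N-1-ap},\qquad \log\ve_j^{-1}=\delta_j^{-(1-a+ap/q)}+C\log\delta_j^{-1},\qquad R_j^{p\gamma}=\delta_j^{-ap\gamma}.
\]

Let $u_j$ be obtained from $u_{j-1}$ by Lemma~\ref{lem:insert} with the parameters $R_j,\bar y_j,\delta_j$. The norm
\[
Q_j(\xi)=\frac{|\xi_t|}{L_j}+\frac{\|\xi_y\|}{R_j}
\]
satisfies $Q_j(\xi)\leq2^{-j}|\xi|$. We define $\ve_jW_j$ as the mollification of $(Q_j-1-\ve_j)_+$ at scale $\ve_j$. Then
\begin{equation}\label{wall}
(Q_j-1-\ve_j)_+\leq\ve_jW_j\leq(Q_j-1)_+ .
\end{equation}
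This completes the induction.

\emph{Step 3. The integrand.} Set $F=F_0+\sum_{j\geq1}W_j$. By \eqref{wall}, $W_j(\xi)=0$ for $|\xi|\leq2^j$, so the sum is locally finite. Hence $F$ is smooth, $F\geq F_0$ and $D^2F\geq\mathrm{Id}$. This gives \ref{F1}, and in case 1) it gives $F(\xi)\geq A(|\xi|)$.

We verify \ref{F2} in case 2). Let $|\eta|\leq1$ and suppose that $W_j(\xi+\eta)\neq0$. Then $Q_j(\xi+\eta)>1$, so $Q_j(\xi)\geq\frac12$. Thus $|\xi_t|\geq L_j/4$ or $|\xi|\geq R_j/4$. As $L_j^q=R_j^p$, in both cases
\[
j\leq R_j^p\leq4^qF(\xi).
\]
So there are at most $4^qF(\xi)$ such indices $j$. For each of them, \eqref{wall} and \eqref{c3} give
\[
W_j(\xi+\eta)\leq\ve_j^{-1}(1+|\xi|)\leq2F(\xi)\exp\big((4^qF(\xi))^\gamma\big).
\]
Since $F_0(\xi+\eta)\leq CF_0(\xi)$ and $F\geq1$, we arrive at
\[
F(\xi+\eta)\leq CF(\xi)^2\exp\big((4^qF(\xi))^\gamma\big)\leq\exp\big(\Lambda F(\xi)^\gamma\big)
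\]
with a suitable $\Lambda$.

\emph{Step 4. The map $u$ and property b).} The difference $u_j-u_{j-1}$ is Lipschitz with constant $2R_j$ and vanishes outside $S_j$. By \eqref{c2} and $p>N-1$,
\[
\sup|u_j-u_{j-1}|\leq24R_j\delta_j\leq C\big(R_j^p|S_j|\big)^{1/p}\leq C2^{-j},\qquad \int_\Omega|Du_j-Du_{j-1}|\,dx\leq C|S_j|H_j(R_j).
\]
Hence $u_j$ converges uniformly and in $W^{1,1}(\Omega)$ to a map $u$. Using \eqref{c2} again, we obtain
\begin{equation}\label{tail}
\int_\Omega|Du-Du_j|\,dx\leq C\ve_j\qquad\text{for all }j\geq1 .
\end{equation}

Put $S_0=\Omega$ and $S_j^*=S_j\setminus\bigcup_{i>j}S_i$ for $j\geq0$. As $\sum|S_j|<\infty$, the sets $S_j^*$ cover almost all of $\Omega$. A.e. on $S_j^*$ we have $Du=Du_j$, and so $Q_i(Du)\leq R_j/R_i\leq1$ for every $i\geq\max\{j,1\}$. For these $i$ the nonnegative smooth function $W_i$ vanishes at $Du$, together with its derivative. Consequently $\sigma=DF(Du)$ satisfies
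\begin{align*}
&F(Du)=F_0(Du_0),\quad \sigma=\sigma_0&&\text{a.e. on }S_0^*,\\
&F(Du)+(1+|Du|)|\sigma|\leq H_j(R_j)&&\text{a.e. on }S_j^*,\ j\geq1 .
\end{align*}
By \eqref{c2}, the functions $F(Du)$, $\sigma$ and $\sigma\cdot Du$ are integrable. In the same way $\sigma_0=DF_{j-1}(Du_0)$, so that $|\sigma_0|\leq H_j(R_j)$ for all $j\geq1$. Therefore
\[
\int_\Omega|\sigma-\sigma_0|\,dx\leq2\sum_{j\geq1}|S_j|H_j(R_j)\leq2\kappa\sum_{j\geq1}4^{-j}\leq\kappa .
\]
Now \eqref{kappa} gives $\int_\Omega\sigma\cdot D\psi\,dx>0$, which proves b).

\emph{Step 5. Property a).} Let $v=u+\vp$, where $\vp\in W_0^{1,1}(\Omega;\R^m)$ and $\mathcal E=\int_\Omega F(Dv)\,dx<\infty$. In the tube $T_j=(0,1)\times(\bar y_j+\delta_j\mathcal R)$ we have $Du_j=(0,R_jP)$, and so
\[
(0,R_jP)+D\vp=Dv+(Du_j-Du).
\]
By \eqref{wall} and $W_j\leq F$, it follows that in $T_j$
\[
\Big(Q_j\big((0,R_jP)+D\vp\big)-1\Big)_+\leq\ve_jF(Dv)+\ve_j+|Du_j-Du| .
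\]
Lemma~\ref{lem:tube}, \eqref{tail} and the definition of $\ve_j$ yield
\begin{equation}\label{pinned}
\int_{T_j}|\vp|\,dx\leq(\mathcal E+C)\,\delta_j^N .
\end{equation}

Both $Du$ and $Dv$ belong to $L^p$, so $\vp\in W^{1,p}(\Omega)$. Thus $h(y)=\int_0^1|\vp(t,y)|\,dt$ belongs to $W^{1,p}((0,1)^{N-1})$. Since $p>N-1$, it has a continuous representative. By \eqref{pinned}, the mean value of $h$ over $\bar y_j+\delta_j\mathcal R$ is at most $C(\mathcal E+1)\delta_j$, and $\delta_j\to0$ by \eqref{c2}. Every point of $(0,1)^{N-1}$ is the limit of a subsequence of $(\bar y_j)$. Hence $h\equiv0$, that is, $v=u$.\qed

\subsubsection*{Proof of Theorem \ref{th:scalar}}

1) Let $B_{3\varrho}\subset\subset\Omega$ be centred at the origin. We have $u\in W^{1,p}(B_{3\varrho})$, where either $p>N-1$, or $p=1$ and $N=2$. For a.e. $r\in(\varrho,2\varrho)$ the trace of $u$ belongs to $W^{1,p}(\partial B_r)$ and is therefore bounded. We fix such an $r$ and a number $k$ with $|u|\leq k$ on $\partial B_r$. Put
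\[
\psi(x)=k\,\frac{(|x|-\varrho)_+}{r-\varrho},\qquad v=\max\{-\psi,\min\{u,\psi\}\}\ \text{ in }B_r,\qquad v=u\ \text{ in }\Omega\setminus B_r .
\]
The traces of $u$ and $v$ on $\partial B_r$ agree, so $v-u\in W_c^{1,1}$. Almost everywhere $Dv$ equals $Du$, $D\psi$ or $-D\psi$, so $F(\cdot,Dv)\in L^1_{loc}$. Finally, $v=0$ in $B_\varrho$. Thus $B_\varrho$ is free, with $\theta=1$ and $w=0$, and Lemma~\ref{lem:EL} applies.

2) Write $\Phi(\tau)=\exp(\exp\tau)$. Its derivative $\Phi'=\Phi\log\Phi$ is positive and convex. Let $H(r)=r^{1-N}(\log r)^{-2}$. Since $N\geq3$, we can choose $r_0<1/3$ such that $H(r)\geq1/r$ for $0<r\leq r_0$. Let $B'=\{|y|<r_0\}\subset\R^{N-1}$, and put
\[
\Omega=(0,1)\times B',\qquad h(y)=\log\log H(|y|),\qquad g(t,y)=t\,h(y).
\]
With $r=|y|$ we have
\[
|Dh|\leq\frac{C}{r|\log r|},\qquad \Phi(h)=\frac{1}{r^{N-1}|\log r|^2},\qquad \Phi'(h)\geq\frac1{r^{N-1}|\log r|}.
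\]
Hence $h\in W^{1,N-1}(B')$ and $\Phi(h)\in L^1(B')$, while $\Phi'(h)$ is not integrable near $y=0$. So $g$ has finite energy, and the direct method gives a unique minimizer $u\in g+W_0^{1,1}(\Omega)$. It belongs to $W^{1,N-1}(\Omega)$.

Fix $0\leq\chi\in C_0^\infty(B')$ with $\chi=1$ near the origin. For a.e. $y$ the boundary condition gives $\int_0^1\partial_tu(t,y)\,dt=h(y)$. By Jensen's inequality,
\begin{equation}\label{infflux}
\int_\Omega\Phi'(\partial_tu)\,\chi(y)\,dx\geq\int_{B'}\Phi'(h)\,\chi\,dy=\infty .
\end{equation}

Suppose that \eqref{EL} holds. Then $\sigma=DF(Du)=\widehat\sigma+(\Phi'(\partial_tu),0)$, where $|\widehat\sigma|\leq C(1+|Du|)^{N-2}\in L^1(\Omega)$. The flux $\mathcal J(t)=\int_{B'}\sigma_t(t,y)\chi(y)\,dy$ belongs to $L^1_{loc}(0,1)$. Testing $\dv\sigma=0$ with products of $\chi$ and a function in $C_0^\infty(0,1)$, we find that its distributional derivative is
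\[
\mathcal J'(t)=\int_{B'}\widehat\sigma_y(t,y)\cdot D\chi(y)\,dy .
\]
This function is integrable over the whole interval $(0,1)$, so $\mathcal J$ is essentially bounded. Since $\widehat\sigma\in L^1(\Omega)$, the left-hand side of \eqref{infflux} is then finite, which is a contradiction.\qed

\section*{Appendix}

\subsubsection*{Proofs of Examples}

\begin{enumerate}
\item For every $\gamma>0$ there is $\Lambda$ such that $Ct^C\leq\exp(\Lambda t^\gamma)$ for $t\geq1$. This applies to the integrand of Theorem~\ref{th:scalar}, because $\Phi(\tau+1)\leq\Phi(\tau)^3$.

\item Each summand is not larger than the sum, and $2\exp(\Lambda t^\gamma)\leq\exp((\Lambda+1)t^\gamma)$ for $t\geq1$.

\item Condition \ref{F1} is clear. By the first two examples it remains to consider $E_k([\xi]_x)$.

For \ref{F2} we need $E_{k-1}(t+C)\leq\Lambda E_k(t)^\gamma$ for $t\geq0$, with $\Lambda$ depending on $\gamma$, $k$ and $C$. This is clear for $k=1$. If it holds for some $k$ with the exponent $1/2$, then $E_{k-1}(t+C)\leq\gamma E_k(t)+C_\gamma$ for each $\gamma>0$. Taking exponentials gives the claim for $k+1$.

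For \ref{F3}, put $d=|x-y|$, $t=[\xi]_y$ and $t'=[\xi]_x$, and assume $E_k(t)\leq d^{-N-1}$. Then $d\leq1$, and $E_i(t)\leq l:=1+(N+1)\log(1/d)$ for $0\leq i\leq k-1$. We claim that
\[
E_i(t')\leq E_i(t)+Cd^\alpha l^{i+1}\qquad\text{for }0\leq i\leq k-1 .
\]
For $i=0$ this follows from the assumption on the seminorms. The quantity $d^\alpha l^{i+1}$ is bounded for $d\leq1$, so the claim for $i$ implies
\[
E_{i+1}(t')\leq E_{i+1}(t)\,(1+Cd^\alpha l^{i+1}).
\]
For $i<k-1$ this gives the claim for $i+1$. For $i=k-1$ it gives \ref{F3}.\qed
\end{enumerate}

\subsubsection*{Proof of Lemma~\ref{lem:jensen}}

Let $K'\subset\Omega$ be a compact neighbourhood of $K$, and let $M=\sup_{K'}F(\cdot,0)\geq1$. Using the absolute continuity of the integral, we choose $\delta_0<1$ such that for all $x\in K$
\[
B(x,\delta_0)\subset K',\qquad \delta_0^{-N-1}\geq2M,\qquad 2\sup J\int_{B(x,\delta_0)}e\,dy\leq1 .
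\]
Fix $x\in K$ and $\delta<\delta_0$, and put $\lambda(y)=\max\{1,2\delta^{N+1}e(y)\}$. Then $1\leq\lambda\leq e$. For a.e. $y\in B(x,\delta)$, convexity gives
\[
F\Big(y,\frac{Du(y)}{\lambda(y)}\Big)\leq\frac{e(y)}{\lambda(y)}+M\leq\delta^{-N-1}\leq|x-y|^{-N-1}.
\]
So \ref{F3} applies and yields
\begin{equation}\label{frozen}
\lambda(y)\,F\Big(x,\frac{Du(y)}{\lambda(y)}\Big)\leq\Lambda\big(e(y)+M\lambda(y)\big)\leq\Lambda(1+M)\,e(y).
\end{equation}
By the choice of $\delta_0$ we have $2\delta^Ne_\delta(x)\leq1$. Hence the measure $d\mu=(1-\delta)\lambda(y)J_\delta(x-y)\,dy$ has mass at most
\[
(1-\delta)\big(1+2\delta^{N+1}e_\delta(x)\big)\leq(1-\delta)(1+\delta)\leq1 .
\]
Moreover, $(1-\delta)Du_\delta(x)=\int\lambda^{-1}Du\,d\mu$. We apply Jensen's inequality to $F(x,\cdot)$, placing the missing mass at the zero matrix. With \eqref{frozen} this gives
\[
F\big(x,(1-\delta)Du_\delta(x)\big)\leq\int F\Big(x,\frac{Du}{\lambda}\Big)d\mu+M\leq\Lambda(1+M)\,e_\delta(x)+M .
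\]
Since $e_\delta\geq1$, the lemma follows.\qed

\subsubsection*{Proof of Lemma~\ref{lem:spheres}}

Let $\omega(r)=\int_{\partial B_r}e\,d\mathcal H^{N-1}$ for $0<r<3\varrho$, and $\omega=0$ otherwise. Then $\omega\in L^1(\R)$, so its Hardy--Littlewood maximal function is finite a.e. Hence for large $M$ the set
\[
G=\Big\{r\in(\varrho,2\varrho):\ \int_{r-\delta}^{r+\delta}\omega\leq M\delta\ \text{ for all }\delta>0\Big\}
\]
has positive measure. Let $|x|\in G$ and $\delta\leq\varrho$. The ball $B(x,\delta)$ lies in $B_{3\varrho}$, between the spheres of radii $|x|\pm\delta$. Therefore $e_\delta(x)\leq M\delta^{1-N}\sup J$. By \eqref{ddelta}, H\"older's inequality and \ref{F1},
\[
|\partial_\delta u_\delta(x)|\leq\big(e_\delta(x)/c\big)^{1/p}\leq C\delta^{\beta-1}.
\]
Integrating in $\delta$, we get $|u_\delta(x)-u(x)|\leq C\delta^\beta$ if $x$ is a Lebesgue point of $u$. In the same way $|u_\delta(x)|\leq|u_\varrho(x)|+C\varrho^\beta\leq C$.\qed

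\subsubsection*{Proof of Lemma~\ref{lem:EL}}

\emph{A sublinear functional.} Let $\mathcal C$ be the set of compactly supported fields $Z\in L^1(\Omega;\Mat)$ such that $F(\cdot,Du+tZ)\in L^1_{loc}(\Omega)$ for some $t>0$. By convexity, $\mathcal C$ is a convex cone. For $Z\in\mathcal C$, monotone convergence gives
\[
I(Z):=\int_\Omega F'(x,Du;Z)\,dx=\inf_{t>0}\frac1t\int_\Omega\big(F(x,Du+tZ)-F(x,Du)\big)\,dx\in[-\infty,\infty).
\]
The functional $I$ is subadditive and positively homogeneous. Let $X$ be the space of compactly supported fields in $L^\infty(\Omega;\Mat)$. For $\zeta\in X$ put
\[
\Gamma(\zeta)=\inf\Big\{I(D\vp+\zeta)-\int_\Omega f\cdot\vp\,dx:\ \vp\in W^{1,1}_c,\ D\vp+\zeta\in\mathcal C\Big\}.
\]
The minimality of $u$ gives $\Gamma(0)=0$.

Let $B$ be a free ball, with the corresponding $\vp_B$, $\theta$ and $w$, and set
\[
C_B=\int_{\supp\vp_B}\big(F(x,Du+D\vp_B)+|f\cdot\vp_B|\big)\,dx<\infty .
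\]
Suppose that $|\zeta|\leq\chi_E$ for a measurable set $E\subset B$, and let $k>0$. On $E$ we have
\[
F(x,Du+D\vp_B+k\zeta)\leq(1-\theta)F(x,Du)+\theta F\Big(x,Dw+\frac{k\zeta}\theta\Big)\leq F(x,Du)+C_{B,k},
\]
where $C_{B,k}$ does not depend on $\zeta$ or $E$. Hence $D\vp_B+k\zeta\in\mathcal C$, and the choice $\vp=\vp_B/k$ gives
\begin{equation}\label{ac}
\Gamma(\zeta)\leq\frac{C_B+C_{B,k}|E|}{k}.
\end{equation}
Every $\zeta\in X$ is a finite sum of bounded fields, each vanishing outside a free ball. It follows that $\Gamma<\infty$ on $X$, and that $\Gamma$ is subadditive and positively homogeneous. From $0=\Gamma(0)\leq\Gamma(\zeta)+\Gamma(-\zeta)$ we see that $\Gamma$ is real valued. By the Hahn--Banach theorem there is a linear functional $\ell\leq\Gamma$ on $X$.

\emph{The equation.} We apply \eqref{ac} to $\pm\zeta$. It shows that $\ell$ is bounded on $L^\infty(B;\Mat)$. Choosing first $k$ large and then $|E|$ small, we also see that $\ell(\chi_E\xi)\to0$ as $|E|\to0$, for $E\subset B$ and any fixed matrix $\xi$. So $E\mapsto\ell(\chi_E\xi)$ is an absolutely continuous measure on $B$. By the Radon--Nikodym theorem and the density of simple functions, $\ell$ is represented on $B$ by an integrable field. These fields agree on overlaps. Hence there is $\sigma\in L^1_{loc}(\Omega;\Mat)$ such that
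\begin{equation}\label{dual}
\int_\Omega\sigma\cdot\zeta\,dx\leq\Gamma(\zeta)\qquad\text{for all }\zeta\in X .
\end{equation}

For $\psi\in C_0^\infty(\Omega;\R^m)$, take $\zeta=D\psi$ and $\vp=-\psi$. This gives $\int\sigma\cdot D\psi\leq\int f\cdot\psi$. Replacing $\psi$ by $-\psi$, we obtain $-\dv\sigma=f$.

Next, let $E\subset\subset\Omega$ be a measurable set on which $Du$ is bounded. Then $\zeta=\chi_E\xi$ belongs to $\mathcal C$, and the choice $\vp=0$ gives $\int_E\sigma\cdot\xi\leq\int_EF'(x,Du;\xi)$. Thus $\sigma\cdot\xi\leq F'(x,Du;\xi)$ a.e., first for all rational $\xi$ and then, by continuity, for all $\xi$. This means that $\sigma\in\partial F(x,Du)$ a.e.

\emph{Integrability of $\sigma\cdot Du$.} Let $B$ be free and $E_k=B\cap\{|Du|\leq k\}$. In \eqref{dual} take
\[
\zeta=-\chi_{E_k}D\vp_B=\theta\chi_{E_k}(Du-Dw),\qquad \vp=\vp_B .
\]
Since $D\vp_B+\zeta=\chi_{\Omega\setminus E_k}D\vp_B\in\mathcal C$, we get
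\[
\theta\int_{E_k}\sigma\cdot(Du-Dw)\,dx\leq C_B .
\]
Here $\sigma\cdot Dw\in L^1(B)$, and $\sigma\cdot Du\geq F(x,Du)-F(x,0)$ is bounded from below on $B$. Letting $k\to\infty$ gives $\sigma\cdot Du\in L^1(B)$.\qed

\subsubsection*{Proof of Lemma~\ref{lem:tube}}

Both sides are continuous in $W^{1,1}$, so we may assume that $\vp$ is smooth and compactly supported. We translate $\bar y$ to the origin, and we put $\nu=z/|z|$ and $\tau=(-z_2,z_1)/|z|$. Since $P\tau=\tau$, we have
\[
\|RP+D_y\vp\|\geq\tau\cdot(RP+D_y\vp)\tau=R+\tau\cdot\partial_\tau\vp .
\]
Therefore
\begin{equation}\label{pointwise}
\frac{|\partial_t\vp|}{L}+\frac{\tau\cdot\partial_\tau\vp}{R}\leq\Big(Q\big((0,RP)+D\vp\big)-1\Big)_+ .
\end{equation}
The set $\delta\mathcal R$ is a union of circles with unit tangent $\tau$, along which $\partial_\tau\tau=-\nu/|z|$. We integrate by parts along these circles and use $|z|>\delta$. For each $t$ this gives
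\[
\int_{\delta\mathcal R}\tau\cdot\partial_\tau\vp\,dy=\int_{\delta\mathcal R}\frac{\nu\cdot\vp}{|z|}\,dy\geq-\frac1\delta\int_{\delta\mathcal R}|\vp|\,dy .
\]
Let $Y(t)=\int_0^t\int_{\delta\mathcal R}|\partial_t\vp|$. Since $\vp(0,\cdot)=0$, we have $\int_{\delta\mathcal R}|\vp(t,y)|\,dy\leq Y(t)$. Let $h(t)$ be the integral of the right-hand side of \eqref{pointwise} over $\delta\mathcal R$. Integrating \eqref{pointwise} in $y$, we get
\[
Y'(t)\leq\frac{L}{R\delta}\,Y(t)+L\,h(t).
\]
Gronwall's inequality yields
\[
\int_T|\vp|\,dx\leq Y(1)\leq L\exp\Big(\frac L{R\delta}\Big)\int_0^1h(t)\,dt,
\]
which is the claim.\qed

\subsubsection*{Proof of Lemma~\ref{lem:insert}}

Let $\psi(y)=(6-|y|)_+$, and let $U(y)$ be the nearest point to $z$ in the closed disc of radius $\psi(y)$ centred at $0\in\R^2$. The map $U$ is Lipschitz, $U(y)=z$ for $|y|\leq3$, and $U(y)=0$ for $|y|\geq6$. Where $|z|<\psi$ we have $DU=P$. Where $|z|>\psi>0$ we have $U=\psi\nu$ and
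\[
DU=\nu\otimes D\psi+\frac{\psi}{|z|}\,\tau\otimes\tau,
\]
with $\nu$ and $\tau$ as in the previous proof. Both $\nu$ and $D\psi=-y/|y|$ are unit vectors orthogonal to $\tau$. Hence $\|DU\|\leq1$ a.e.

The map $\Pi(y)=\min\{|y|,2(|y|-6)_+\}\,y/|y|$ is $2$-Lipschitz. It vanishes for $|y|\leq6$ and is the identity for $|y|\geq12$. We set
\[
\widetilde v(y)=v\Big(\bar y+\delta\,\Pi\Big(\frac{y-\bar y}\delta\Big)\Big)+R\delta\,U\Big(\frac{y-\bar y}\delta\Big).
\]
The first term is constant in $B(\bar y,6\delta)$, and the second term vanishes outside this ball. Each of them is Lipschitz with constant $R$. Thus $\|D\widetilde v\|\leq R$ a.e., and since the cube is convex, $\widetilde v$ is Lipschitz with constant $R$. The other two properties follow directly from the formula.\qed

\end{document}
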